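\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cu}[1]{\mathcal{#1}}
\newcommand{\til}[1]{\widetilde{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Km}{Km}

\begin{document}

\title[Hyperbolic special Lagrangians]{Hyperbolic special Lagrangians and\\ multi-sections in abelian threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every polarized abelian threefold, with its flat metric, contains embedded special Lagrangian submanifolds diffeomorphic to closed hyperbolic $3$-manifolds. They can be chosen Hamiltonian isotopic to ramified multi-sections of any given linear SYZ fibration, and they cover an explicit manifold tiled by sixteen right-angled dodecahedra. As a consequence, the Thurston geometries carried by closed special Lagrangians in a polarized abelian threefold are exactly $\bb{E}^3$, $\bb{H}^2\times\bb{R}$ and $\bb{H}^3$. The proof uses a K3 surface with two Kummer structures and an existence theorem for special Lagrangian mapping tori in an adiabatic limit.
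\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

According to Strominger, Yau and Zaslow \cite{SYZ}, mirror Calabi--Yau manifolds should carry dual special Lagrangian torus fibrations. A Lagrangian which covers the base $r$ times should then be transformed into a holomorphic vector bundle of rank $r$ on the mirror \cite{AP, LYZ}, and special Lagrangians should correspond to stable objects \cite{Thomas}. Flat tori are the first place to test this picture, since both the Ricci-flat metric and the fibration are explicit.

Chan and Suen \cite{CS} studied the transform for immersed multi-sections which are unramified over the base. On the $2$-torus they matched Lagrangian surgery of such multi-sections with extension of the mirror bundles. In higher dimensions one has to allow ramification, because a connected unramified multi-section of a linear fibration is always a torus. So one would like to know which other special Lagrangians a flat torus contains.

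In complex dimension three, the usual constructions give a short list. Fixed loci of antiholomorphic involutions, which are a rich source in other Calabi--Yau manifolds \cite{Bryant}, are unions of affine subtori. Hyperk\"ahler rotation gives products of a surface and a circle. Surgery at transverse intersection points gives connected sums \cite{Joyce, Lee}. Lifts of tropical curves give graph manifolds \cite{MR, Li}. This suggests the following

\begin{question}\label{ques:main}
Is every closed special Lagrangian in a flat complex $3$-torus a connected sum of graph manifolds? In particular, can it be a hyperbolic manifold?
\end{question}

Negative curvature is a real obstruction in neighbouring situations. By a theorem of Viterbo and Eliashberg \cite[Theorem 1.7.5]{EGH}, no closed hyperbolic $3$-manifold has a Lagrangian embedding in $\bb{C}^3$, in $T^*T^3$, or in the product of a polarized abelian surface with a cylinder. Nevertheless, we have

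\begin{theorem}[=Theorem \ref{thm:main}]\label{thm:main_intro}
Let $X$ be any polarized abelian threefold, with the flat K\"ahler metric of the polarization. Then $X$ contains closed embedded special Lagrangian submanifolds which are diffeomorphic to hyperbolic $3$-manifolds of arbitrarily large volume. Given a linear Lagrangian fibration of $X$, they can be chosen Hamiltonian isotopic to ramified multi-sections of it.
\end{theorem}

Since special Lagrangians are calibrated \cite{HL}, these submanifolds minimize volume in their homology classes. The theorem also completes the list of geometries.

\begin{corollary}[=Corollary \ref{cor:geometries}]
In every polarized abelian threefold, the Thurston geometries carried by closed embedded special Lagrangians are exactly $\bb{E}^3$, $\bb{H}^2\times\bb{R}$ and $\bb{H}^3$.
\end{corollary}

The proof has three steps. In Section \ref{sec:example} we construct one hyperbolic Lagrangian $L$ in $A\times T^2$, for a particular abelian surface $A$. It is tiled by sixteen right-angled dodecahedra, and it is swept out by a loop of holomorphic curves of genus $7$ in $A$. In Section \ref{sec:adiabatic} we prove that a Lagrangian swept out in this way is Hamiltonian isotopic to a special Lagrangian once $T^2$ is long and thin (Theorem \ref{thm:adiabatic}). In Section \ref{sec:abelian} we pass from this single example to all polarized abelian threefolds by lifting to finite covers.

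\begin{remark}
Several ingredients come from earlier work. The hyperbolic structure on $L$ is the one in Thurston's virtual fibration of the right-angled dodecahedral orbifold; see \cite{Sullivan}. The sixteen elliptic curves in Section \ref{sec:example} form one of Hirzebruch's configurations \cite{Hirzebruch}. Pairs of Kummer structures were used by Bogomolov and Tschinkel \cite{BT} to construct holomorphic Lagrangian surfaces; see also \cite{RS}. Sweeping out calibrated submanifolds by holomorphic curves in hyperk\"ahler fibres is the idea of Donaldson and Scaduto \cite{DS}. It was carried out for families of spheres in K3 fibrations by Chiu and Lin \cite{CL}; see \cite{Li} for an overview. We know of no earlier hyperbolic special Lagrangian in a flat torus.
\end{remark}

\begin{remark}
We do not prove that these Lagrangians are unobstructed in the sense of Floer theory, so we do not construct their mirror bundles. We also do not know whether there are hyperbolic examples of dimension greater than three.
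\end{remark}

\section{Special Lagrangians in flat tori}\label{sec:prelim}

\subsection{Flat tori and multi-sections}

Let $X=V/\Lambda$ be a real $6$-torus with a constant symplectic form $\omega$ and a compatible constant complex structure $J$. Let $\Omega$ be a nonzero constant $(3,0)$-form. We call $(X,\omega,J)$ a {\em polarized abelian threefold} if $\omega$ takes rational values on $\Lambda$.

The restriction of $\Omega$ to a Lagrangian submanifold never vanishes. A connected Lagrangian $L$ is {\em special} if $\im(e^{-i\theta}\Omega)|_L=0$ for some constant $\theta$. In that case $e^{-i\theta}\Omega|_L$ is a volume form, so
\begin{equation}\label{eqn:period}
\int_L\Omega\neq 0
\end{equation}
when $L$ is closed. Being special is unaffected by rescaling $\omega$ or $\Omega$.

A {\em linear Lagrangian fibration} is the quotient map $\pi:X\to B$ by a Lagrangian subtorus. Its fibres are special for every compatible $J$. Every polarized abelian threefold has such fibrations.

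\begin{definition}
A closed oriented Lagrangian submanifold $L\subset X$ is a {\em ramified multi-section} of $\pi$ if $\pi|_L$ has finite fibres and, for one of the orientations of $B$, is an orientation preserving local diffeomorphism on a dense open subset of $L$.
\end{definition}

\subsection{A perturbation lemma}

We need a form of the deformation theory of McLean \cite{McLean} in which the ellipticity constant is allowed to be small.

Let $L$ be a closed connected oriented Lagrangian submanifold of a closed symplectic $6$-manifold $(M,\omega)$. Fix a metric and a volume form $\mu$ on $L$. Identify a neighbourhood of $L$ symplectically with a neighbourhood of the zero section of $T^*L$. Signs are chosen so that the vertical vector $v(\xi)$ defined by $\xi\in T^*_xL$ satisfies
\begin{equation}\label{eqn:vertical}
(\iota_{v(\xi)}\omega)|_{T_xL}=-\xi.
\end{equation}
A $3$-form $\Psi$ on $M$ determines a quadratic form $q_\Psi$ on $T^*L$ by
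$$\xi\wedge(\iota_{v(\xi)}\Psi)|_L=q_\Psi(\xi)\,\mu.$$
Any other vector satisfying \eqref{eqn:vertical} has the form $v(\xi)+w$ with $w\in T_xL$, and
\begin{equation}\label{eqn:change}
\xi\wedge(\iota_{v(\xi)+w}\Psi)|_L=q_\Psi(\xi)\,\mu+\xi(w)\,\Psi|_L.
\end{equation}

\begin{lemma}\label{lem:perturb}
Let $\cu{P}$ be a $C^\infty$-bounded set of closed $3$-forms on $M$, each with integral zero over $L$. There is a constant $c>0$ with the following property. Suppose that $\Psi\in\cu{P}$ and $0<\lambda\leq 1$ satisfy
$$q_\Psi(\xi)\geq\lambda|\xi|^2\quad\text{for all }\xi\in T^*L,\qquad \big\|\Psi|_L\big\|_{H^3}\leq c\lambda^{10}.$$
Then $\Psi$ vanishes on an embedded Lagrangian Hamiltonian isotopic to $L$.
\end{lemma}

\begin{proof}
Constants $C$ below are independent of $\Psi$ and $\lambda$. Write $H^k_0$ for the Sobolev functions on $L$ with $\mu$-average zero. For small $f\in H^5_0$, regard $df$ as a map $L\to M$ and put $F(f)=(df)^*\Psi/\mu$. By Stokes' theorem $F(f)\in H^3_0$.

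Locally, $F(f)$ is a polynomial in the second derivatives of $f$ whose coefficients are smooth functions of the point and of $df$. In dimension three, $H^3$ is an algebra and is preserved by composition with smooth functions. Hence on a fixed ball in $H^5_0$ we have $F(f)=F(0)+\cu{L}f+Q(f)$, where $Q(0)=0$ and
\begin{equation}\label{eqn:quadratic}
\|Q(f)-Q(f')\|_{H^3}\leq C(\|f\|_{H^5}+\|f'\|_{H^5})\|f-f'\|_{H^5}.
\end{equation}

By Cartan's formula, $(\cu{L}f)\mu=d\big((\iota_{v(df)}\Psi)|_L\big)$. Thus
$$-\int_Lf(\cu{L}f)\,\mu=\int_Lq_\Psi(df)\,\mu\geq\lambda\|df\|_{L^2}^2.$$
The Lax--Milgram theorem and elliptic regularity show that $\cu{L}:H^5_0\to H^3_0$ is invertible. By the Poincar\'e inequality we also have
\begin{equation}\label{eqn:energy}
\|df\|_{L^2}\leq C\lambda^{-1}\|\cu{L}f\|_{H^{-1}}
\end{equation}
for every $f\in H^1$. Let $D$ be a product of $j$ vector fields, taken from a fixed finite set spanning $TL$. The commutator $[\cu{L},D]$ has order at most $j+1$ and uniformly bounded smooth coefficients. Applying \eqref{eqn:energy} to $Df$ gives
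$$\|f\|_{H^{j+1}}\leq C\lambda^{-1}\big(\|\cu{L}f\|_{H^{j-1}}+\|f\|_{H^j}\big),\qquad 1\leq j\leq 4.$$
So $\cu{L}^{-1}:H^3_0\to H^5_0$ has norm at most $C_0\lambda^{-5}$, for a uniform constant $C_0$.

Put $r=2C_0c\lambda^5$. By \eqref{eqn:quadratic}, if $c$ is small then $f\mapsto-\cu{L}^{-1}(F(0)+Q(f))$ is a contraction of the ball of radius $r$ in $H^5_0$. Its fixed point solves $F(f)=0$ and lies in $C^3$. The principal symbol of $F$ at $f$ differs from the one at $0$ by at most $Cr|\xi|^2$, and $Cr\leq\lambda/2$ for small $c$. Hence the equation is elliptic at $f$, and $f$ is smooth. The graph of $df$ is the required Lagrangian.
\end{proof}

Keeping $\lambda$ fixed, we recover a standard openness statement.

\begin{corollary}\label{cor:open}
Let $L\subset(X,\omega,J)$ be a closed connected embedded special Lagrangian. For every constant $\omega$-compatible $J'$ close enough to $J$, the submanifold $L$ is Hamiltonian isotopic to a special Lagrangian of $(X,\omega,J')$.
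\end{corollary}

\begin{proof}
Let $\Omega_{J'}$ be the constant $(3,0)$-form for $J'$ with $\int_L\Omega_{J'}=1$. By \eqref{eqn:period} it exists and is continuous for $J'$ near $J$. Put $\Psi_{J'}=\im\Omega_{J'}$, so that $\int_L\Psi_{J'}=0$ and $\Psi_J|_L=0$.

Use the metric induced by $J$ and the volume form $\mu=\Omega_J|_L$. The vector $J\xi^\sharp$ satisfies \eqref{eqn:vertical}, and $\iota_{J\xi^\sharp}\im\Omega_J=\iota_{\xi^\sharp}\re\Omega_J$. So \eqref{eqn:change} gives $q_{\Psi_J}(\xi)=|\xi|^2$. Lemma \ref{lem:perturb} with $\lambda=1/2$ now applies to $\Psi_{J'}$ for $J'$ near $J$.
\end{proof}

\section{A dodecahedral multi-section}\label{sec:example}

\subsection{Two Kummer structures}

For a complex $2$-torus $A$, let $\til{A}$ be the blow-up of $A$ at its sixteen $2$-torsion points. The quotient $\Km(A)=\til{A}/\{\pm1\}$ is a K3 surface. The double cover $\til{A}\to\Km(A)$ is branched along the images of the sixteen exceptional curves. The holomorphic $2$-forms on $A$ and on $\Km(A)$ are identified by pulling back to $\til{A}$. We use the following converse.

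\begin{theorem}[Nikulin \cite{Nikulin}]\label{thm:nikulin}
Let $Y$ be a complex K3 surface containing sixteen pairwise disjoint smooth rational curves. Then $Y\cong\Km(A)$ for a complex $2$-torus $A$, in such a way that these curves form the branch locus of $\til{A}\to Y$.
\end{theorem}

Let $\zeta=e^{\pi i/3}$, so that $\zeta^2=\zeta-1$. Put
$$\cu{O}=\bb{Z}[\zeta],\qquad E=\bb{C}/\cu{O},\qquad Y=\Km(E\times E),$$
and let $(x,y)$ be the coordinates on $E\times E$. For $b\in E[2]$, consider the elliptic curves
$$D_{\infty,b}=\{x=b\},\qquad D_{a,b}=\{y-ax=b\}\quad(a=0,1,\zeta).$$
Any two of the linear forms $x,\ y,\ y-x,\ y-\zeta x$ have determinant a unit of $\cu{O}$. So two of these sixteen curves are either parallel and disjoint, or meet transversally in a single point, which is $2$-torsion. Their strict transforms in the blow-up are therefore pairwise disjoint.

Each strict transform is preserved by $-1$ and meets the exceptional divisor transversally in four points. Its image $N_{a,b}\subset Y$ is thus a smooth rational curve. We apply Theorem \ref{thm:nikulin} to the sixteen disjoint curves $N_{a,b}$. This gives a second torus $A$ and maps
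$$A\xleftarrow{\ \varphi\ }\til{A}\xrightarrow{\ p\ }Y,$$
where $\varphi$ is the blow-down and $p$ is a double cover branched along $\bigcup N_{a,b}$.

Let $\sigma_Y$ be the $2$-form on $Y$ corresponding to $2\,dx\wedge dy$. Let $\sigma$ be the constant $2$-form on $A$ with $\varphi^*\sigma=p^*\sigma_Y$.

\begin{lemma}\label{lem:rational}
The class $[\re\sigma]$ is rational, and $A$ contains an elliptic curve.
\end{lemma}

\begin{proof}
The periods of $dx\wedge dy$ lie in $\cu{O}$, and $2\re\cu{O}=\bb{Z}$. So $[\re(2\,dx\wedge dy)]$ is rational. Pullback by a surjective morphism of compact complex surfaces is injective on cohomology and defined over $\bb{Q}$, so it both preserves and detects rationality. Hence $[\re\sigma_Y]$ and $[\re\sigma]$ are rational.

The torus $A$ is algebraic because $Y$ is. Since $\rho(\Km(A))=\rho(A)+16$, it has the same Picard number as $E\times E$, namely $4$. An abelian surface of Picard number $4$ is a product of elliptic curves \cite{SM}.
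\end{proof}

\subsection{The Lagrangian}

Consider the real $3$-torus
$$S=\{(\zeta/4+u,\,y):u\in\bb{R}/\bb{Z},\ y\in E\}\subset E\times E.$$
The number $\im(\zeta/2)=\sqrt{3}/4$ does not lie in $\im\cu{O}=\frac{\sqrt3}{2}\bb{Z}$. So the circle $\zeta/4+\bb{R}/\bb{Z}$ in $E$ is disjoint from its negative, and in particular it avoids $E[2]$. It follows that $S$ embeds in $Y$, and that $E\times E$ and $Y$ are isomorphic near $S$.

The torus $S$ misses the curves $N_{\infty,b}$. It meets the other twelve curves in the disjoint circles
$$R_{a,b}=\{y=a(\zeta/4+u)+b\},\qquad a\in\{0,1,\zeta\},\quad b\in E[2].$$
Define
$$L=p^{-1}(S)\subset\til{A}.$$
Near a point over $R_{a,b}$, the surface $\til{A}$ has holomorphic coordinates $(x,w)$ with $w^2=y-ax-b$, and $L$ is given by $x\in\zeta/4+\bb{R}$. So $L$ is a closed smooth $3$-manifold, and it is a double cover of $S$ branched along the twelve circles.

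The same coordinates show that $u:L\to\bb{R}/\bb{Z}$ is a submersion. Its fibre $C_u$ is a smooth complex curve, a double cover of $E$ branched at twelve points. Thus $C_u$ is connected of genus $7$, and $L$ is connected and oriented.

Since $2\re\cu{O}=\bb{Z}$, the formula $h=-2\re y$ defines a smooth map $h:L\to\bb{R}/\bb{Z}$. We use $u$ and $h$ also for the last two coordinates on
$$M=A\times\bb{R}/\bb{Z}\times\bb{R}/\bb{Z},\qquad\omega=\re\sigma+du\wedge dh.$$
By Lemma \ref{lem:rational}, $\omega$ is a rational constant symplectic form. Choose a one-dimensional complex subtorus $F\subset A$. Then
$$\pi_M:M\to(A/F)\times\bb{R}/\bb{Z},\qquad(z,u,h)\mapsto(z\bmod F,\,u)$$
is a linear Lagrangian fibration.

\begin{proposition}\label{prop:lagrangian}
The map $(\varphi,u):L\to A\times\bb{R}/\bb{Z}$ is an embedding. The map $(\varphi,u,h):L\to M$ is a Lagrangian embedding, and its image is a ramified multi-section of $\pi_M$.
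\end{proposition}

\begin{proof}
The exceptional curves of $\varphi$ are the curves $p^{-1}(N_{a,b})$. The curve $C_u$ meets each of them at most once. The intersection is transverse, since in the coordinates above the two curves are $\{x=\mathrm{const}\}$ and $\{w=0\}$. Hence $\varphi$ embeds each $C_u$ in $A$. As $u$ is a submersion, $(\varphi,u)$ is an injective immersion of a compact manifold.

On $S$ we have $dx=du$. Therefore on $L$
$$\varphi^*\re\sigma=p^*\re(2\,du\wedge dy)=-du\wedge dh,$$
which is the Lagrangian condition.

Finally, a curve of genus $7$ is not contained in a translate of $F$. So each $C_u\to A/F$ is a nonconstant holomorphic map, and the last assertion follows.
\end{proof}

\subsection{The hyperbolic structure}

\begin{proposition}\label{prop:hyperbolic}
The manifold $L$ has a hyperbolic metric in which it is tiled by sixteen regular right-angled dodecahedra.
\end{proposition}

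\begin{proof}
Identify $S$ with $(\bb{R}/4\bb{Z})^3$ by
$$4u=s_1+s_2+s_3,\qquad 4y=s_2+s_3\zeta.$$
With $x=\zeta/4+u$ we compute
\begin{align*}
4(y-x)&=-(s_1+s_3)+(s_3-1)\zeta,\\
4(y-\zeta x)&=(s_2+1)-(s_1+s_2+1)\zeta.
\end{align*}
The branch locus is given by the conditions $4(y-ax)\in2\cu{O}$ for $a=0,1,\zeta$. So it consists of three families of lines parallel to the axes:
$$\{s_2,s_3\text{ even}\},\qquad\{s_1,s_3\text{ odd}\},\qquad\{s_1\text{ even},\ s_2\text{ odd}\}.$$

These families are invariant under $2\bb{Z}^3$. Tile $S$ by the eight translates under $2\bb{Z}^3$ of the cube
$$P=[-1,1]\times[-1,1]\times[0,2].$$
The branch locus meets $P$ in six segments, one bisecting each face:
$$\{s_2=0,\ s_3\in\{0,2\}\},\qquad\{s_1=\pm1,\ s_3=1\},\qquad\{s_1=0,\ s_2=\pm1\}.$$
Their endpoints are the midpoints of the twelve edges of $P$. Take these midpoints as extra vertices and the six segments as extra edges. Each face of $P$ is then divided into two pentagons, and three pentagons meet at each of the twenty vertices. Thus $P$ is a combinatorial dodecahedron.

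The complement of the six segments in $P$ is simply connected, so each of the eight cells has two lifts to $L$. This decomposes $L$ into sixteen embedded dodecahedra. In $S$, a half of a cube edge is surrounded by four cells, and $L\to S$ is unbranched over its interior. A bisecting segment is surrounded by two cells, and $L\to S$ is branched along it with order two. Hence every edge in $L$ is surrounded by exactly four cells.

Replace each cell by the regular hyperbolic dodecahedron with dihedral angles $\pi/2$. Glue the faces by the isometries which induce the given identifications of vertices. The total angle around each edge is $2\pi$, so the result is a hyperbolic manifold away from the vertices. The link of a vertex is a $2$-sphere with a metric of constant curvature one. It is therefore the round sphere, and the hyperbolic structure extends over the vertex.

The resulting hyperbolic manifold has the same barycentric subdivision as $L$. So the two are homeomorphic, and hence diffeomorphic, since they have dimension three.
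\end{proof}

\section{Special Lagrangian mapping tori}\label{sec:adiabatic}

In this section $A$ is any complex $2$-torus, with complex structure $I$ and a nonzero constant holomorphic $2$-form $\sigma$. Choose linear coordinates $z_j=x_j+iy_j$ with $\sigma=dz_1\wedge dz_2$, and put
$$\kappa=dx_1\wedge dy_1+dx_2\wedge dy_2,\qquad\eta=\im\sigma.$$
As before, let $M=A\times(\bb{R}/\bb{Z})^2$ and $\omega=\re\sigma+du\wedge dh$. For $\eps>0$, let $J_\eps$ be the complex structure on $M$ with holomorphic coordinates
$$x_1+ix_2,\qquad y_1-iy_2,\qquad\eps^{-1/2}u+i\eps^{1/2}h.$$
In these coordinates $\omega$ is the standard K\"ahler form. A $(3,0)$-form is
$$\Omega_\eps=(\kappa-i\eta)\wedge(du+i\eps\,dh),$$
so that
$$\re\Omega_\eps=\kappa\wedge du+\eps\,\eta\wedge dh,\qquad\im\Omega_\eps=-\eta\wedge du+\eps\,\kappa\wedge dh.$$

\begin{theorem}\label{thm:adiabatic}
Let $L\subset(M,\omega)$ be a closed Lagrangian submanifold such that
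\begin{itemize}
\item[a)] the projection $M\to A\times\bb{R}/\bb{Z}$ forgetting $h$ restricts to an embedding of $L$;
\item[b)] $u|_L$ is a submersion whose fibres project to connected complex curves $C_u\subset(A,I)$.
\end{itemize}
Then for all sufficiently small $\eps>0$, the submanifold $L$ is Hamiltonian isotopic to an embedded special Lagrangian of $(M,\omega,J_\eps)$.
\end{theorem}

By b), $\mu=(\kappa\wedge du)|_L$ is a volume form. Also $(\eta\wedge du)|_L=0$, because $\sigma$ vanishes on complex curves. For $\eps$ in a small interval $[0,\eps_0]$, put
$$\tau_\eps=\frac{\int_L\im\Omega_\eps}{\int_L\re\Omega_\eps},\qquad\Psi_\eps=\im\Omega_\eps-\tau_\eps\re\Omega_\eps.$$
These depend smoothly on $\eps\in[0,\eps_0]$, and
$$\tau_\eps=O(\eps),\qquad\int_L\Psi_\eps=0,\qquad\Psi_0=-\eta\wedge du,\qquad\Psi_0|_L=0.$$
For $\eps>0$, a Lagrangian on which $\Psi_\eps$ vanishes is special. The equation degenerates at $\eps=0$, so we first solve it to high order in $\eps$ and then apply Lemma \ref{lem:perturb}. All error terms in this section hold in every $C^k$ norm, for fixed metrics independent of $\eps$.

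\subsection{Approximate solutions}

Let $f$ be a function on $M$ which is independent of $h$, and define $X_f$ by $\iota_{X_f}\omega=-df$. Then $X_f=X_A+(\partial_uf)\partial_h$, where $X_A$ is tangent to $A$ and $\iota_{X_A}\re\sigma=-d_Af$. Since $\iota_{X_A}\sigma$ has type $(1,0)$, we get $\iota_{X_A}\eta=d_Af\circ I$. Hence
\begin{equation}\label{eqn:contraction}
\iota_{X_f}\Psi_0=-(d_Af\circ I)\wedge du.
\end{equation}
On each $C_u$, the form $-d_Af\circ I$ restricts to $*d(f|_{C_u})$, where $*$ is the Hodge star of the curve.

A {\em shear} is a map $(z,u,h)\mapsto(z,u,h+g(u))$, where $g:\bb{R}/\bb{Z}\to\bb{R}$ has integral zero. It is the time-one Hamiltonian flow of a primitive of $g$.

\begin{lemma}\label{lem:formal}
For every $k\geq1$ there is a smooth family $\Phi_\eps$, $\eps\in[0,\eps_0]$, of Hamiltonian diffeomorphisms of $M$ commuting with translation in $h$, such that $\Phi_0$ is a shear and
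$$(\Phi_\eps^*\Psi_\eps)|_L=O(\eps^k).$$
\end{lemma}

\begin{proof}
For $k=1$ take the identity. Suppose that $\Phi_\eps$ has been constructed for some $k$, and write
$$(\Phi_\eps^*\Psi_\eps)|_L=\eps^k\rho\,\mu+O(\eps^{k+1}).$$
The left side has integral zero, so $\int_L\rho\,\mu=0$. Let $\bar\rho(u)$ be the average of $\rho$ over $(C_u,\kappa)$. The area of $C_u$ does not depend on $u$, so $\int\bar\rho\,du=0$. We remove $\bar\rho$ by a shear, and $\rho-\bar\rho$ by moving the curves.

Choose $g:\bb{R}/\bb{Z}\to\bb{R}$ with integral zero and $g'=-\bar\rho$. Let $S_\eps$ be the shear defined by $\eps^{k-1}g$. Then
$$S_\eps^*\Psi_\eps=\Psi_\eps+\eps^kg'(\kappa-\tau_\eps\eta)\wedge du=\Psi_\eps-\eps^k\bar\rho\,\kappa\wedge du+O(\eps^{k+1}).$$

Since $C_u$ is connected, the Poisson equation
$$d{*}d(f|_{C_u})=-(\rho-\bar\rho)\,\kappa|_{C_u}$$
has a unique solution of average zero. It depends smoothly on $u$, so it defines a smooth function $f$ on $L$. By a), $f$ extends to a function on $M$ independent of $h$. Let $G_\eps$ be the flow of $X_f$ for time $\eps^k$. Then
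$$G_\eps^*S_\eps^*\Psi_\eps=\Psi_\eps+\eps^k\Theta+O(\eps^{k+1}),\qquad\Theta=-\bar\rho\,\kappa\wedge du+d\iota_{X_f}\Psi_0.$$
By \eqref{eqn:contraction}, $\Theta$ is pulled back from $A\times\bb{R}/\bb{Z}$, so $\Phi_0^*\Theta=\Theta$. The same formula gives
$$\Theta|_L=-\bar\rho\,\mu-(\rho-\bar\rho)\,\mu=-\rho\,\mu.$$
Therefore $S_\eps\circ G_\eps\circ\Phi_\eps$ has the required properties for $k+1$.
\end{proof}

\subsection{Exact solutions}

\begin{proof}[Proof of Theorem \ref{thm:adiabatic}]
Take $k=11$ in Lemma \ref{lem:formal}. Put $\Psi'_\eps=\Phi_\eps^*\Psi_\eps$ and $q_\eps=q_{\Psi'_\eps}$. The forms $\Psi'_\eps$ are closed and $C^\infty$-bounded, and they have integral zero over $L$. The quadratic forms $q_\eps$ depend smoothly on $\eps\in[0,\eps_0]$. We claim that for some $c_0>0$ and all small $\eps>0$,
\begin{equation}\label{eqn:coercive}
q_\eps(\xi)\geq c_0\,\eps\,|\xi|^2.
\end{equation}

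First let $\eps=0$. As $\Phi_0$ is a shear, $\Psi'_0=\Psi_0$. By a), any $\xi\in T^*_xL$ is the restriction of $df_x$ for a function $f$ independent of $h$. The vector $X_f$ satisfies \eqref{eqn:vertical}. So \eqref{eqn:change} and \eqref{eqn:contraction} give
$$q_0(\xi)=\big|\xi|_{TC_u}\big|^2,$$
where the norm is that of the K\"ahler metric $\kappa$. Thus $q_0$ is positive semidefinite, with kernel spanned by $du$.

Next let $\xi=du$. The vector $\partial_h$ satisfies \eqref{eqn:vertical}, and it is preserved by $\Phi_\eps$. Hence
$$\iota_{\partial_h}\Psi'_\eps=\eps\,\Phi_\eps^*(\kappa-\tau_\eps\eta)=\eps\kappa+O(\eps^2).$$
Since $\Psi'_\eps|_L=O(\eps^{11})$, formula \eqref{eqn:change} gives $q_\eps(du)=\eps+O(\eps^2)$.

Now write $\xi=\xi'+t\,du$ with $\xi'$ orthogonal to $du$. The mixed term of $q_\eps$ vanishes at $\eps=0$. So there are constants $c_1,C>0$ such that, for small $\eps$,
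$$q_\eps(\xi)\geq c_1|\xi'|^2-C\eps|t||\xi'|+\frac{\eps}{2}t^2\geq(c_1-C^2\eps)|\xi'|^2+\frac{\eps}{4}t^2.$$
This proves \eqref{eqn:coercive}.

For small $\eps$ we have $\|\Psi'_\eps|_L\|_{H^3}\leq c(c_0\eps)^{10}$, so Lemma \ref{lem:perturb} applies with $\lambda=c_0\eps$. It gives an embedded Lagrangian $L_\eps$, Hamiltonian isotopic to $L$, on which $\Psi'_\eps$ vanishes. Then $\Phi_\eps(L_\eps)$ is special.
\end{proof}

\section{Special Lagrangians in abelian threefolds}\label{sec:abelian}

\begin{theorem}\label{thm:main}
Let $(X,\omega_X,J_X)$ be a polarized abelian threefold and let $\pi:X\to B$ be a linear Lagrangian fibration. Then $X$ contains closed connected embedded special Lagrangians which are Hamiltonian isotopic to ramified multi-sections of $\pi$, and are diffeomorphic to covers of the hyperbolic manifold $L$ of Section \ref{sec:example}. The degrees of these covers, and hence their hyperbolic volumes, can be taken arbitrarily large.
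\end{theorem}

\begin{proof}
Let $L\subset(M,\omega)$ and $\pi_M$ be as in Section \ref{sec:example}. By Proposition \ref{prop:lagrangian} and Theorem \ref{thm:adiabatic}, $L$ is Hamiltonian isotopic to a special Lagrangian for some $J_\eps$. By Corollary \ref{cor:open}, the same holds for all $J$ in a nonempty open set $U$ of constant $\omega$-compatible complex structures.

Write $M=V/\Lambda$ and $X=V_X/\Lambda_X$. Both symplectic forms are rational. So we can choose symplectic bases of $\Lambda\otimes\bb{Q}$ and $\Lambda_X\otimes\bb{Q}$ whose first three vectors are tangent to the fibres. In these bases, the linear symplectic isomorphisms $V_X\to V$ which preserve the fibre direction form the group
$$\left\{\begin{pmatrix}1&N\\0&1\end{pmatrix}\begin{pmatrix}G&0\\0&{}^tG^{-1}\end{pmatrix}:\ G\in GL(3,\bb{R}),\ N={}^tN\right\}.$$
The compatible complex structures form the Siegel upper half-space, on which this group acts transitively by $Z\mapsto GZ\,{}^tG+N$. The rational points of the group are dense. Hence there is a rational symplectic isomorphism $g:V_X\to V$, preserving the fibre direction, with $J=gJ_Xg^{-1}\in U$.

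Let $L'\subset M$ be a special Lagrangian for $J$ which is Hamiltonian isotopic to $L$. Choose an integer $m_0>0$ with $m_0g(\Lambda_X)\subset\Lambda$. For each integer $m\geq1$, the linear map $mm_0g$ induces a finite covering
$$\psi_m:(X,J_X)\to(M,J).$$
It is holomorphic, it satisfies $\psi_m^*\omega=(mm_0)^2\omega_X$, and it lies over a finite covering of the bases of the two fibrations.

Every component of $\psi_m^{-1}(L')$ is therefore an embedded special Lagrangian in $X$. Every component of $\psi_m^{-1}(L)$ is a ramified multi-section of $\pi$ and a finite cover of $L$. The Hamiltonian isotopy from $L$ to $L'$ lifts to $X$ and matches these components.

It remains to bound the degree from below. Let $H\subset\Lambda$ be the image of $\pi_1(L)$. It is nonzero, since otherwise $L'$ would lift to $V$, contradicting \eqref{eqn:period}. A component of $\psi_m^{-1}(L)$ covers $L$ with degree
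$$[H:H\cap mm_0g(\Lambda_X)]\geq[H:H\cap m\Lambda],$$
and this tends to infinity with $m$.
\end{proof}

\begin{corollary}\label{cor:geometries}
Let $X$ be a polarized abelian threefold. The Thurston geometries carried by closed connected embedded special Lagrangians of $X$ are exactly $\bb{E}^3$, $\bb{H}^2\times\bb{R}$ and $\bb{H}^3$.
\end{corollary}

\begin{proof}
Lagrangian subtori give $\bb{E}^3$, and Theorem \ref{thm:main} gives $\bb{H}^3$. Let $C\subset A$ be one of the curves of genus $7$ from Section \ref{sec:example}. Then $C\times\bb{R}/\bb{Z}\times\{0\}$ is special Lagrangian in $(M,\omega,J_\eps)$. The proof of Theorem \ref{thm:main} embeds a finite cover of it in $X$ as a special Lagrangian. This gives $\bb{H}^2\times\bb{R}$.

Conversely, let $K\subset X$ be a closed connected special Lagrangian. The form $\Omega$ is a product of three closed $1$-forms. So by \eqref{eqn:period} there are three classes in $H^1(K;\bb{R})$ with nonzero product, and the same is true for every finite cover of $K$.

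We now use the standard description of the geometries \cite{Scott}. Closed manifolds modelled on $S^3$, $S^2\times\bb{R}$ or $\mathrm{Sol}$ have $b_1\leq1$. Those modelled on $\mathrm{Nil}$ or $\til{SL}_2(\bb{R})$ are finitely covered by oriented circle bundles with nonzero Euler number over closed oriented surfaces. By the Gysin sequence, the first real cohomology of such a bundle is pulled back from the surface, so all its triple cup products vanish. This excludes the other five geometries.
\end{proof}

We end by showing that a hyperbolic example must use all six periods of the torus.

\begin{proposition}
Let $K$ be a closed connected embedded special Lagrangian in a polarized abelian threefold $X=V/\Lambda$. If $K$ admits a hyperbolic metric, then the image of $\pi_1(K)$ has finite index in $\Lambda$.
\end{proposition}

\begin{proof}
Otherwise the image lies in a sublattice $\Lambda_0\subset\Lambda$ of rank $5$, and $K$ lifts to $V/\Lambda_0$. Since $\omega$ is rational, its restriction to $\Lambda_0$ has a radical $\bb{Z}e$ of rank one. Write $\Lambda_0=\Lambda_1\oplus\bb{Z}e$ and $V_1=\Lambda_1\otimes\bb{R}$. Then $V_1$ is a symplectic subspace and $e\in V_1^\omega$. So
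$$V/\Lambda_0=(V_1/\Lambda_1)\times(V_1^\omega/\bb{Z}e)$$
is the symplectic product of a rational $4$-torus and a cylinder.

The first factor admits a compatible complex structure making it an abelian surface. A compact part of the second factor embeds symplectically in a sphere of large area. Thus $K$ is Lagrangian in a uniruled projective threefold. This contradicts the theorem of Viterbo and Eliashberg \cite[Theorem 1.7.5]{EGH}, which says that a closed Lagrangian submanifold of a uniruled K\"ahler manifold of complex dimension at least three has no metric of negative sectional curvature.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} does not extend to all flat K\"ahler tori. By \eqref{eqn:period}, a closed special Lagrangian is Poincar\'e dual to a nonzero class $\alpha\in H^3(X;\bb{Q})$, and this class satisfies $\alpha\wedge[\omega]=0$. For each such $\alpha$ this is a nontrivial linear condition on $\omega$. So for a very general $\omega$ there is no closed special Lagrangian at all.
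\end{remark}

\end{document}
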